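\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newtheorem{asu}{Assumption}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}{\boldsymbol{1}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\vt}{\vartheta}

\title{Root--$n$ Estimation of Dynamic Discrete Choice Models with Fixed Effects and Unrestricted Serial Correlation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In dynamic discrete choice models, fixed effects enter the continuation value and cannot be differenced out of payoffs. This paper proposes an estimator of the payoff coefficients and the discount factor that allows fixed effects of any dimension, latent states, and shocks of unknown distribution with arbitrary serial correlation. It solves no dynamic program. It requires two continuous covariates that differ in persistence and whose innovations are independent of the unobservables. The parameters are globally identified under a sign condition on average state dependence. In the switching cost model, two observed choices identify them and the mean switching cost. The estimator is root--$n$ asymptotically normal and centered if $n(\beta\rho)^{2T}\to0$, where $\beta$ is the discount factor and $\rho$ is the persistence of the covariates. A matching lower bound shows that the minimax rate is $n^{-1/2}+(\beta\rho)^{T}$.
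\end{abstract}

\section{Introduction}

Dynamic discrete choice (DDC) models describe agents who take into account how today's decision changes tomorrow's payoffs. Their parameters are learned from the persistence of observed choices. But persistence also comes from whatever the researcher does not observe. Most applications separate the two by assuming that the unobservables consist of serially independent logit shocks and, at most, a few discrete types.

Fixed effects are the usual way to avoid such assumptions. In a DDC model, however, they interact with every state variable through the continuation value. Chen (2022), who corrects the incidental parameter bias of nonlinear panel estimators by simulation, closes by asking whether fixed effects can be brought into DDC models. A correction of that kind would need a parametric law for the shocks and one dynamic program per individual. Its theory would also need the number of periods $T$ to be proportional to the number of individuals $n$.

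This paper shows that all three can be dispensed with. The agent's objective is a discounted linear index in observed covariates plus an unspecified random function of her entire path of decisions. That function absorbs fixed effects, switching costs, latent states and persistent taste shocks. The estimator has two steps. The first measures how current and later choices respond to an innovation in the covariates. The second finds the coefficients $\theta$ and the discount factor $\beta$ at which the discounted sum of these responses is a gradient, as the envelope theorem says it must be.

There are three main results. Theorem~\ref{thm:id} establishes global identification of $(\theta,\beta)$ from conditions on the primitives, with no completeness or rank assumption on choice probabilities. In the entry and exit model, it also shows that two choices per agent identify $\theta$, $\beta$ and the mean switching cost. True state dependence is thus separated from arbitrary serial correlation even though agents look ahead. Theorem~\ref{thm:clt} shows that the estimator is root--$n$ asymptotically normal, with no bias to correct, once $T$ exceeds
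\begin{equation}\label{eq:threshold}
\frac{\log n}{2\log\{1/(\beta\rho)\}}
\end{equation}
by a diverging amount. Here $\rho$ is the largest autoregressive root of the covariates. Theorem~\ref{thm:minimax} shows that this threshold is exact in the minimax sense, including its constant.

The gradient restriction is a form of Slutsky symmetry and is easy to derive. The difficulty is to show that it has a unique and nondegenerate solution when almost nothing is known about the choice probabilities. The proof integrates them around large circles in the space of innovations. On such a circle the agent is undecided about one date at a time. The integrals can therefore be evaluated in the limit without solving her problem, and their discounted sum vanishes only at the true discount factor.

The generality has a price. The parameters $\theta$ and $\beta$ are common to all agents, and the covariates follow an exogenous vector autoregression. Their individual means and initial values may depend on the unobservables in any way, but their innovations may not. The mean switching cost is identified from the tails of the innovations, and no root--$n$ rate is claimed for it.

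\subsection*{Related Literature}

The first related literature concerns heterogeneity in the model of Rust (1987). Kasahara and Shimotsu (2009) and Arcidiacono and Miller (2011) use finite mixtures. Hu and Shum (2012) allow a scalar Markov unobservable under injectivity conditions. Bunting (2022) verifies injectivity for continuous permanent types, with logit shocks and a known discount factor. Berry and Compiani (2023) use instruments to obtain identified sets under serial correlation. The closest fixed effects result is that of Aguirregabiria, Gu and Luo (2021), who identify switching costs and certain duration effects under independent logit shocks. They allow heterogeneous discount factors and any dependence between the effects and the covariate history, so neither model contains the other. Their method conditions on constant exogenous states and does not recover $\theta$ or $\beta$.

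Second, the discount factor is not identified without restrictions on payoffs (Magnac and Thesmar, 2002). Komarova et al.\ (2018), Abbring and Daljord (2020) and Liu and Lin (2026) study restrictions that help when the shocks are independent over time with known distribution. Norets and Tang (2014) and Buchholz, Shum and Xu (2021) leave the distribution unknown but keep serial independence. None of these papers point identifies the discount factor when the unobservables have both an unknown distribution and unrestricted persistence.

Third, bias corrections for panels (Hahn and Newey, 2004; Chen, 2022) have been extended to high orders by Dhaene and Weidner (2023) and Bonhomme, Jochmans and Weidner (2024), and for average effects by Beyhum et al.\ (2026). These methods use a likelihood that is known up to finitely many parameters per individual. No such likelihood is available here.

Several tools are borrowed. That choice probabilities form a gradient is the Williams--Daly--Zachary theorem (McFadden, 1981). Allen and Rehbeck (2019) use the resulting symmetry to identify static models with additive heterogeneity, and theirs is the closest antecedent of the present approach. Shi, Shum and Song (2018) use the associated inequalities in static panels. Envelope formulas weighted by impulse responses appear in Pavan, Segal and Toikka (2014). Recovering a mean by integrating over a regressor follows Lewbel (2000), and Fox and Lazzati (2017) use large supports to identify complementarities in static choice. The instruments combine ideas of Bierens (1982), Stoker (1986), Powell, Stock and Stoker (1989) and Arellano and Bover (1995).

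\subsection*{Structure of the Paper}

Section~\ref{sec:model} sets out the model, Section~\ref{sec:est} defines the estimator, and Section~\ref{sec:asy} states the results. Section~\ref{sec:con} lists open questions. All proofs are in Appendices~\ref{app:aux} and~\ref{app:main}.

\section{Dynamic Discrete Choice Model with Fixed Effects}\label{sec:model}

The individual subscript is omitted where possible. At each date $t=0,1,\dots$ an agent makes a choice $y_t\in\{0,1\}$. She may also make other decisions $d_t$, which need not be observed. The covariates $x_t\in\R^k$, $k\ge2$, follow
\begin{equation}\label{eq:var}
x_t=\mu+Ax_{t-1}+\eta_t ,
\end{equation}
where the intercept $\mu$ is specific to the individual. A random element $\xi$, with values in an arbitrary space, collects $\mu$, $x_{-1}$, the choices before date $0$, the fixed effects and the whole sequence of unobserved shocks. The agent maximizes
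\begin{equation}\label{eq:obj}
\E\Big[\sum_{t\ge0}\beta_0^t\,y_t\,x_t'\theta_0+U(y,d,\xi)\Big],\qquad y=(y_t)_{t\ge0},\quad d=(d_t)_{t\ge0},
\end{equation}
where $0<\beta_0<1$. The first coordinate of $\theta_0$ is normalized to one, so payoffs are measured in units of the first covariate. The parameter $\vt=(\theta,\beta)$ has $k$ free coordinates.

What the agent knows about $\xi$ is described by increasing $\sigma$--fields $\mathcal G_t\subset\sigma(\xi)$. She sees $\eta_0$ and then follows a \emph{plan}, that is, a process $(y_t,d_t)$ adapted to $\mathcal G_t\vee\sigma(\eta_1,\dots,\eta_t)$. The function $U$, the law of $\xi$ and the fields $\mathcal G_t$ are all unknown.

The data are $n$ independent copies of $(y_0,\dots,y_{T-1};x_{-1},\dots,x_T)$. As is usual in the DDC literature, $A$ comes from a first step that uses only the covariates. It is treated as known except in Theorem~\ref{thm:clt}(ii).

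\begin{example}[Switching costs]\label{ex:switch}
Let the flow payoff be $y_t(x_t'\theta_0+\alpha+\gamma y_{t-1}+\varepsilon_t)$, so that
\[
U=\sum_{t\ge0}\beta_0^t\,y_t(\alpha+\gamma y_{t-1}+\varepsilon_t).
\]
Both $\alpha$ and $\gamma$ are individual effects, and $(\varepsilon_t)$ is any process with bounded second moments. This is the usual model of entry and exit. It is also a forward--looking version of the labor force participation model of Hyslop (1999).
\end{example}

\begin{example}[Experience and satiation]\label{ex:lags}
Replace $\gamma y_{t-1}$ by $\sum_{j\ge1}\gamma_jy_{t-j}$, with individual coefficients satisfying $\sum_j(\E\gamma_j^2)^{1/2}<\infty$. Positive coefficients describe experience or habit, and negative ones describe satiation.
\end{example}

\begin{example}[Many alternatives]
Let $y_t$ indicate the alternative whose payoff is shifted by $x_t$, and let $d_t$ record which other alternative is taken if $y_t=0$. The remaining payoffs belong to $U$ and need not be specified.
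\end{example}

\subsection{The Incidental Parameter Problem}

In Example~\ref{ex:switch} the agent chooses $y_t=1$ when $x_t'\theta_0+\alpha+\gamma y_{t-1}+\varepsilon_t+\beta_0\Delta_t$ is positive, where $\Delta_t$ is a difference of continuation values. Even with independent shocks, $\Delta_t$ is a nonlinear function of $x_t$ that varies across individuals. With serial correlation it also depends on the agent's private history. Each period then brings new nuisance quantities, so estimating them does not become easier as $T$ grows.

\section{The Symmetry Estimator}\label{sec:est}

Let $p_t(z)=P(y_t=1\mid\eta_0=z)$ and define the vector field
\begin{equation}\label{eq:m}
m_\vt(z)=\sum_{t\ge0}\beta^t\,p_t(z)\,(A^t)'\theta ,\qquad z\in\R^k .
\end{equation}
A change $dz$ in $\eta_0$ moves $x_t$ by $A^t\,dz$ and does not enter $U$. By the envelope theorem, $m_{\vt_0}$ is therefore the gradient of the average value function, and its cross derivatives are symmetric.

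\subsection{An Example with Two Covariates}

Take $A=\mathrm{diag}(\rho_1,\rho_2)$, $\theta_0=(1,\theta_{02})'$ and standard normal innovations. Let $R_j(t)$ be the covariance of $y_t$ with the $j$th coordinate of $\eta_0$. Integration by parts shows that $R_j(t)$ is the average derivative of $p_t$ in direction $j$. Symmetry then reads
\begin{equation}\label{eq:example}
\sum_{t\ge0}(\beta_0\rho_1)^tR_2(t)=\theta_{02}\sum_{t\ge0}(\beta_0\rho_2)^tR_1(t).
\end{equation}
No unobservable appears in this equation. The innovation $\eta_0$ is itself hidden by $\mu$, but
\[
\zeta=(x_0-Ax_{-1})-(x_T-Ax_{T-1})=\eta_0-\eta_T
\]
is observed. Since $\eta_T$ is independent of earlier choices, $R_j(t)=\E[\zeta_jy_t]$ for $t<T$. The terms with $t\ge T$ cannot be estimated, and they are geometrically small.

\subsection{General Estimation Procedures}

One equation cannot determine two parameters, so the estimator uses symmetry at every $z$. Suppose that $\eta_t\sim\mathcal N(0,\Sigma)$; Proposition~\ref{prop:kernel} treats an unknown density. For vectors $a$ and $b$, write $a\wedge b=ab'-ba'$. For $\omega\in\R^k$ and $\im=\sqrt{-1}$, define the instrument
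\[
g(\zeta)(\omega)=e^{\im\omega'\zeta}\,(\Sigma^{-1}\zeta-2\im\omega).
\]
Vector and matrix functions of $\omega$ are treated as elements of real Hilbert spaces. Their norm $\|\cdot\|$ is the $L^2$ norm under the standard normal distribution of $\omega$.

\medskip
\noindent\textbf{Algorithm:} Computing the symmetry estimator.
\begin{enumerate}
\item[(i)] Form $\zeta_i$ for each individual, and compute $\widehat N_t=n^{-1}\sum_i g(\zeta_i)y_{it}$ for $t<T$.
\item[(ii)] Set $\widehat M(\vt)=\sum_{t<T}\beta^t\,\widehat N_t\wedge(A^t)'\theta$.
\item[(iii)] Let $\widehat\vt$ minimize $\|\widehat M(\vt)\|^2$ over the parameter space $\Theta$.
\end{enumerate}

\begin{remark}[Computation]
Equation~\eqref{eq:example} is the case $\omega=0$. The integral over $\omega$ is Gaussian and has a closed form. For given $\beta$ the criterion is a convex quadratic in $\theta$, so the only nonconvex search is over the scalar $\beta$.
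\end{remark}

\section{Asymptotic Properties}\label{sec:asy}

\begin{asu}[Covariates]\label{a:x}
(i) The $\eta_t$ are i.i.d.\ with mean zero, and the sequence is independent of $\xi$. Their density $f$ is positive everywhere, and their characteristic function has no zeros. The variables $\eta_t$, $\mu$ and $x_{-1}$ have finite second moments.
(ii) $A$ is diagonalizable over $\mathbb C$, with spectral radius $\rho<1$.
(iii) $A$ has real eigenvectors $e_1,e_2$ with eigenvalues $0<\rho_1<\rho_2$, and $\theta_0'e_1$ and $\theta_0'e_2$ are nonzero.
\end{asu}

Part (iii) says that the index $x_t'\theta_0$ has two components that decay at different speeds. Two innovations can then have the same effect today and different effects later.

\begin{asu}[Behavior]\label{a:u}
(i) For every $z$, the agent follows a plan that maximizes \eqref{eq:obj} given $\eta_0=z$. Her decisions are jointly measurable in $z$ and the other random variables.
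(ii) $|U|$ is bounded by an integrable function of $\xi$. For some $C_t=C_t(\xi)$ with $\sup_t\E C_t^2<\infty$,
\begin{equation}\label{eq:lip}
|U(y,d,\xi)-U(\tilde y,d,\xi)|\le\sum_{t\ge0}\beta_0^t\,C_t\,|y_t-\tilde y_t|\quad\text{for all }y,\tilde y,d.
\end{equation}
\end{asu}

Part (ii) holds in Examples~\ref{ex:switch} and~\ref{ex:lags} when the effects have finite second moments. It says that a large enough incentive can overturn any single choice.

For a nonrandom path $\sigma\in\{0,1\}^\infty$, let $v(\sigma)=\sup_d\E\,U(\sigma,d,\xi)$, where the supremum is over adapted $d$. Let $\sigma^t$ be the path that equals one before date $t$ and zero from then on. Write $0$ and $1$ for the constant paths, and set
\[
\Gamma_t=v(1)+v(0)-v(\sigma^t)-v(1-\sigma^t).
\]
This is the average complementarity between choices before $t$ and choices from $t$ on. Note that $\Gamma_0=0$.

\begin{asu}[State dependence]\label{a:g}
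The numbers $\Gamma_1,\Gamma_2,\dots$ are all nonnegative or all nonpositive, and they are not all zero.
\end{asu}

In Example~\ref{ex:switch}, $\Gamma_t=\beta_0^t\,\E\gamma$ for $t\ge1$, so the assumption is simply $\E\gamma\ne0$. In Example~\ref{ex:lags} it holds if the means $\E\gamma_j$ have a common sign and are not all zero. Individual signs may differ. Some link between periods is indispensable, because without one the choices do not depend on $\beta_0$.

\begin{asu}[Parameter space]\label{a:theta}
$\Theta$ is the product of a compact convex set of normalized coefficients and an interval $[\beta_L,\beta_U]\subset(0,1)$. The point $\vt_0$ is interior to $\Theta$.
\end{asu}

\subsection{Identification}

The $p_t$ need not be differentiable. A bounded field $m$ is called \emph{curl--free} if $\int\nabla\varphi\wedge m\,dz=0$ for every compactly supported $C^1$ function $\varphi$.

\begin{proposition}[Symmetry]\label{prop:sym}
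Under Assumptions~\ref{a:x} and~\ref{a:u}, $m_{\vt_0}$ is curl--free.
\end{proposition}

\begin{theorem}[Global identification]\label{thm:id}
Let Assumptions~\ref{a:x} and~\ref{a:u} hold, with $f$ unknown.
\begin{enumerate}
\item[(i)] For any $T\ge2$, the distribution of the data identifies $f$, $p_0,\dots,p_{T-1}$ and $\theta_0$. In Example~\ref{ex:switch} it also identifies $\E\gamma$, and it identifies $\beta_0$ if $\E\gamma\neq0$.
\item[(ii)] In the general model, add Assumption~\ref{a:g}. Then $\vt_0$ is the only parameter with $\beta\in(0,1)$ for which $m_\vt$ is curl--free. Moreover, no derivative of $m_\vt$ at $\vt_0$ in a nonzero direction is curl--free.
\end{enumerate}
\end{theorem}

The main step is Lemma~\ref{lem:circ}. It shows that the line integral of $p_t(z)(A^t)'\theta_0$ around a large circle converges to
\begin{equation}\label{eq:ct}
c_t=\beta_0^{-t}(\Gamma_{t+1}-\Gamma_t).
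\end{equation}
The agent is undecided about date $t$ at two opposite points of the circle. The fixed effect and the taste shock contribute equally at both points and cancel. Only the interaction with choices at other dates remains. In Example~\ref{ex:switch},
\begin{equation}\label{eq:closed}
c_0=\beta_0\,\E\gamma,\qquad c_1=(\beta_0-1)\,\E\gamma ,
\end{equation}
so $\E\gamma=c_0-c_1$ and $\beta_0=c_0/(c_0-c_1)$. The estimator does not use this limit. The limit only serves to prove that ordinary moments, with finite variances, have a unique and regular zero.

\subsection{Asymptotic Normality}

The mean $N_t=\E[g(\zeta)y_t]$ is the same for all $T>t$. Define
\[
M(\vt)=\sum_{t\ge0}\beta^tN_t\wedge(A^t)'\theta,\qquad Y_i=\sum_{t<T}\beta_0^t\,y_{it}(A^t)'\theta_0 .
\]
Let $G$ be the derivative of $M$ at $\vt_0$, let $G^*$ be its adjoint, and put $\Lambda=(G^*G)^{-1}G^*$.

\begin{theorem}[Root--$n$ estimation]\label{thm:clt}
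Let Assumptions~\ref{a:x}--\ref{a:theta} hold with $\eta_t\sim\mathcal N(0,\Sigma)$. Let $n\to\infty$ with $n(\beta_0\rho)^{2T}\to0$.
\begin{enumerate}
\item[(i)] The matrix $G^*G$ is invertible, and
\begin{equation}\label{eq:lin}
\sqrt n(\widehat\vt-\vt_0)=-\frac1{\sqrt n}\sum_{i=1}^n\Lambda\{g(\zeta_i)\wedge Y_i\}+o_p(1)\xrightarrow{d}\mathcal N(0,\Omega).
\end{equation}
Here $\Omega$ is the limit of the variance of one summand, and its sample analog is consistent. It is positive definite if the vectors $(A^t)'\theta_0$ span $\R^k$, as they always do when $k=2$.
\item[(ii)] Suppose that $\tau=(A,\Sigma)$ is replaced by an estimator with $\sqrt n(\widehat\tau-\tau)=n^{-1/2}\sum_i\psi_i+o_p(1)$. Let the $\psi_i$ be i.i.d.\ and centered, and let $\psi_i$, $\mu$ and $x_{-1}$ have bounded fourth moments. Then the expansion in \eqref{eq:lin} holds with $D_T\psi_i$ added inside the braces, where $D_T=\E\,\partial_\tau\{g(\zeta_i)\wedge Y_i\}$ is bounded in $T$.
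\end{enumerate}
\end{theorem}

\begin{remark}[Finite horizons]
If the decision problem ends at date $T-1$, all sums stop there and $\Gamma_T=0$. The same proofs apply with no truncation error. The estimator is then root--$n$ asymptotically normal for every fixed $T\ge2$.
\end{remark}

Normal innovations are convenient for removing $\mu$. They are not needed when $\eta_0$ is observed, for example when $\mu$ is common and known. Let $K$ be a compactly supported $C^1$ kernel of order $s$. Let $\widehat f_i$ be the kernel estimator of $f$ with bandwidth $h$ that omits individual $i$.

\begin{proposition}[Unknown innovation density]\label{prop:kernel}
Let Assumptions~\ref{a:x}--\ref{a:theta} hold, let $\eta_0$ be observed, and let $f$ have bounded derivatives of orders $0,\dots,s+1$. In the algorithm, replace $g(\zeta_i)(\omega)$ by
\[
-e^{\im\omega'\eta_{i0}}\{\im\omega\widehat f_i(\eta_{i0})+2\nabla\widehat f_i(\eta_{i0})\}.
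\]
If $nh^{k+2}\to\infty$, $nh^{2s}\to0$ and $n(\beta_0\rho)^{2T}\to0$, then $\sqrt n(\widehat\vt-\vt_0)$ converges to a centered normal distribution.
\end{proposition}

\subsection{The Required Number of Periods}

A different estimator might conceivably need fewer periods. To rule this out, fix $A$, $\Sigma$, $\Theta$ and $\bar\beta\in(\beta_L,\beta_U)$. Let $\mathcal P(\bar\beta,\kappa)$ be the class of models that satisfy Assumptions~\ref{a:x}--\ref{a:theta}, with $\mathcal N(0,\Sigma)$ innovations, $\beta_0\le\bar\beta$ and
\begin{equation}\label{eq:kappa}
\|M(\vt)\|\ge\kappa\,|\vt-\vt_0|\quad\text{for all }\vt\in\Theta .
\end{equation}
Every model that meets the other requirements satisfies \eqref{eq:kappa} for some $\kappa>0$. Fixing $\kappa$ excludes sequences along which identification fades. The class places no common bound on the size of the unobservables.

\begin{theorem}[Minimax rate]\label{thm:minimax}
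Suppose that the eigenvalues of $A$ are distinct and lie in $(0,1)$. For each sufficiently small $\kappa>0$ there are constants $0<c<C<\infty$ such that, for all $n,T\ge1$,
\[
c\,\{n^{-1/2}+(\bar\beta\rho)^T\}\le\inf_{\widetilde\vt}\ \sup_{\mathcal P(\bar\beta,\kappa)}\E|\widetilde\vt-\vt_0|\le C\,\{n^{-1/2}+(\bar\beta\rho)^T\}.
\]
The infimum is over all estimators, and $\widehat\vt$ attains the upper bound. The lower bound holds already within Example~\ref{ex:switch}. When $k=2$, it holds for each of $\theta$ and $\beta$ separately.
\end{theorem}

Uniform root--$n$ estimation is thus possible exactly when $T$ falls short of \eqref{eq:threshold}, evaluated at $\bar\beta$, by at most a constant. For $n=10{,}000$, expression \eqref{eq:threshold} is about $7$ if $\beta\rho=0.5$ and about $21$ if $\beta\rho=0.8$. The lower bound is consistent with identification from two periods, since that argument uses arbitrarily rare innovations.

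\section{Conclusion}\label{sec:con}

The payoff coefficients and the discount factor of a DDC model can be estimated at the parametric rate without modeling the unobservables. The number of periods required is logarithmic in $n$, with a constant determined by discounting and by the persistence of the covariates.

Three questions remain open. First, the estimator uses the innovation of a single date and is not claimed to be efficient. Its finite--sample behavior has not been studied here. Second, it would be useful to know which further restrictions make the mean switching cost estimable at the parametric rate. Third, counterfactuals that change the law of the covariates generally require more information about $U$ than is recovered here.

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}

Abbring, J. and \O. Daljord (2020). Identifying the discount factor in dynamic discrete choice models. \emph{Quantitative Economics} 11.

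Aguirregabiria, V., J. Gu and Y. Luo (2021). Sufficient statistics for unobserved heterogeneity in structural dynamic logit models. \emph{Journal of Econometrics} 223.

Allen, R. and J. Rehbeck (2019). Identification with additively separable heterogeneity. \emph{Econometrica} 87.

Arcidiacono, P. and R. Miller (2011). Conditional choice probability estimation of dynamic discrete choice models with unobserved heterogeneity. \emph{Econometrica} 79.

Arellano, M. and O. Bover (1995). Another look at the instrumental variable estimation of error-components models. \emph{Journal of Econometrics} 68.

Berry, S. and G. Compiani (2023). An instrumental variable approach to dynamic models. \emph{Review of Economic Studies} 90.

Beyhum, J., G. Dhaene, C. Pakel and M. Weidner (2026). Approximate operator inversion for average effects in nonlinear panel models. arXiv:2605.05037.

Bierens, H. (1982). Consistent model specification tests. \emph{Journal of Econometrics} 20.

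Bonhomme, S., K. Jochmans and M. Weidner (2024). A Neyman-orthogonalization approach to the incidental parameter problem in likelihood models. arXiv:2412.10304, revised 2026.

Buchholz, N., M. Shum and H. Xu (2021). Semiparametric estimation of dynamic discrete choice models. \emph{Journal of Econometrics} 223.

Bunting, J. (2022). Continuous permanent unobserved heterogeneity in dynamic discrete choice models. arXiv:2202.03960.

Chen, S. (2022). Indirect inference for nonlinear panel models with fixed effects. arXiv:2203.10683.

Dhaene, G. and M. Weidner (2023). Approximate functional differencing. arXiv:2301.13736.

Fox, J. and N. Lazzati (2017). A note on identification of discrete choice models for bundles and binary games. \emph{Quantitative Economics} 8.

Hahn, J. and W. Newey (2004). Jackknife and analytical bias reduction for nonlinear panel models. \emph{Econometrica} 72.

Hu, Y. and M. Shum (2012). Nonparametric identification of dynamic models with unobserved state variables. \emph{Journal of Econometrics} 171.

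Hyslop, D. (1999). State dependence, serial correlation and heterogeneity in intertemporal labor force participation of married women. \emph{Econometrica} 67.

Kasahara, H. and K. Shimotsu (2009). Nonparametric identification of finite mixture models of dynamic discrete choices. \emph{Econometrica} 77.

Komarova, T., F. Sanches, D. Silva Junior and S. Srisuma (2018). Joint analysis of the discount factor and payoff parameters in dynamic discrete choice models. \emph{Quantitative Economics} 9.

Kotlarski, I. (1967). On characterizing the gamma and the normal distribution. \emph{Pacific Journal of Mathematics} 20.

Lewbel, A. (2000). Semiparametric qualitative response model estimation with unknown heteroscedasticity or instrumental variables. \emph{Journal of Econometrics} 97.

Liu, H. and Z. Lin (2026). Identifying the discount factor in dynamic discrete choice with backward autoregressions. arXiv:2611.35350.

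Magnac, T. and D. Thesmar (2002). Identifying dynamic discrete decision processes. \emph{Econometrica} 70.

McFadden, D. (1981). Econometric models of probabilistic choice. In \emph{Structural Analysis of Discrete Data with Econometric Applications}. MIT Press.

Norets, A. and X. Tang (2014). Semiparametric inference in dynamic binary choice models. \emph{Review of Economic Studies} 81.

Pavan, A., I. Segal and J. Toikka (2014). Dynamic mechanism design: A Myersonian approach. \emph{Econometrica} 82.

Powell, J., J. Stock and T. Stoker (1989). Semiparametric estimation of index coefficients. \emph{Econometrica} 57.

Rust, J. (1987). Optimal replacement of GMC bus engines: An empirical model of Harold Zurcher. \emph{Econometrica} 55.

Shi, X., M. Shum and W. Song (2018). Estimating semi-parametric panel multinomial choice models using cyclic monotonicity. \emph{Econometrica} 86.

Stoker, T. (1986). Consistent estimation of scaled coefficients. \emph{Econometrica} 54.
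\par}

\appendix
\numberwithin{equation}{section}

\section{Auxiliary Results}\label{app:aux}

Assumptions~\ref{a:x} and~\ref{a:u} are maintained. Write $\nu_t=(A^t)'\theta_0$, and rescale $e_1,e_2$ so that $\theta_0'e_1=\theta_0'e_2=1$. The variable $\bar x_t=x_t-A^t\eta_0$ is a function of $(\xi,\eta_1,\dots,\eta_t)$, and its second moments are bounded in $t$. Given $\eta_0=z$, the agent maximizes
\begin{equation}\label{eq:red}
\E\Big[\sum_t\beta_0^t\ell_ty_t+\widetilde U\Big],\qquad \ell_t=\nu_t'z,\qquad\widetilde U=U+\sum_t\beta_0^ty_t\bar x_t'\theta_0 .
\end{equation}
Neither $\widetilde U$ nor the set of plans depends on $z$. The function $\widetilde U$ satisfies \eqref{eq:lip} with $\widetilde C_t=C_t+|\bar x_t'\theta_0|$. Because $\eta_0$ is independent of $(\xi,\eta_1,\eta_2,\dots)$, a version of $p_t(z)$ is $\E y_t$ under the plan chosen at $z$. This version is used throughout.

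\begin{lemma}[Large incentives]\label{lem:large}
If a plan maximizes \eqref{eq:red} for a bounded sequence $(\ell_t)$, then $P(y_t\neq\ind\{\ell_t>0\})\le\E\widetilde C_t^2/\ell_t^2$ whenever $\ell_t\neq0$.
\end{lemma}

\begin{proof}
Call the event $B$. Replacing $y_t$ by the constant $\ind\{\ell_t>0\}$, and leaving all other decisions unchanged, gives another plan. Optimality implies
$|\ell_t|P(B)\le\E[\widetilde C_t\ind_B]\le(\E\widetilde C_t^2)^{1/2}P(B)^{1/2}$.
\end{proof}

\begin{lemma}[Separation of dates]\label{lem:sep}
Let the vectors $b_t$ and the scalars $a_t$ be absolutely summable. If $\sum_tp_tb_t$ is curl--free, then $\nu_t\wedge b_t=0$ for all $t$. If $\sum_ta_tp_t=0$ almost everywhere, then $a_t=0$ for all $t$.
\end{lemma}

\begin{proof}
Since $\nu_t'e_j=\rho_j^t$, the hyperplanes $\{\nu_t'z=0\}$ are distinct. Their surface measures $S_t$ are therefore mutually singular. By Lemma~\ref{lem:large}, $p_t(Rz)\to\ind\{\nu_t'z>0\}$ almost everywhere as $R\to\infty$. Both hypotheses survive rescaling and bounded limits, so they hold with these indicators in place of the $p_t$. The distributional gradient of the $t$th indicator is $\nu_tS_t/|\nu_t|$. The hypotheses thus give, respectively,
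\[
\sum_t\frac{\nu_t\wedge b_t}{|\nu_t|}\,S_t=0\qquad\text{and}\qquad\sum_t\frac{a_t\nu_t}{|\nu_t|}\,S_t=0 .
\]
Both series converge in total variation on bounded sets. By mutual singularity, every coefficient is zero.
\end{proof}

Write $z=u_1e_1+u_2e_2+w$, with $w$ in a fixed complement of the span of $e_1,e_2$. Let $\pi$ be a smooth compactly supported density for $w$; both are omitted when $k=2$. Let $\chi$ be smooth and nonincreasing, equal to one on $(-\infty,1]$ and to zero on $[2,\infty)$. With $\varphi_R(z)=\chi(|u|/R)\pi(w)$, define
\[
\mathcal L_R(m)=\iint\big\{(\partial_{u_1}\varphi_R)\,m'e_2-(\partial_{u_2}\varphi_R)\,m'e_1\big\}\,du\,dw .
\]
The integrand is $e_1'(\nabla\varphi_R\wedge m)e_2$, so $\mathcal L_R$ vanishes on curl--free fields.

\begin{lemma}[Integrals around large circles]\label{lem:circ}
$\mathcal L_R(p_t\nu_t)$ is bounded uniformly in $R$ and $t$. As $R\to\infty$, it converges to the number $c_t$ in \eqref{eq:ct}.
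\end{lemma}

\begin{proof}
\textbf{Step 1: reduction to one circle.} In polar coordinates, $\mathcal L_R(m)$ is an average of the clockwise line integrals $\oint m'dz$ over the circles $|u|=r$. The averaging density of $(r,w)$ is $-R^{-1}\chi'(r/R)\pi(w)$, which vanishes for $r<R$. It is therefore enough to bound these line integrals uniformly and to find their limit as $r\to\infty$ for fixed $w$.

Absorb $\sum_s\beta_0^sy_s\nu_s'w$ into $\widetilde U$. The moments $\E\widetilde C_s^2$ remain bounded, uniformly in $s$ and in $w$ in the support of $\pi$. Now $\ell_s=\rho_1^su_1+\rho_2^su_2$. Let $r_t=r(\rho_1^{2t}+\rho_2^{2t})^{1/2}$. For $|\ell|<r_t$, the circle has two points at which $\ell_t=\ell$. Call them $u^+$ and $u^-$, with $u^+$ on the side of the direction $(\rho_2^t,-\rho_1^t)$. Clockwise motion decreases $\ell_t$ at $u^+$ and increases it at $u^-$. Hence
\begin{equation}\label{eq:loop}
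\oint p_t\,\nu_t'dz=\int_{-r_t}^{r_t}\{p_t(u^-)-p_t(u^+)\}\,d\ell .
\end{equation}
By Lemma~\ref{lem:large},
\begin{equation}\label{eq:dom}
|p_t(u^\pm)-\ind\{\ell>0\}|\le\min(1,C/\ell^2),
\end{equation}
where $C$ does not depend on $t$, $r$ or $w$. This proves the uniform bound.

\textbf{Step 2: the limit of $p_t(u^\pm)$.} Fix $\ell$ and consider $u^+$. As $r\to\infty$, $|\ell_s|\to\infty$ for each $s\ne t$. The limiting sign is positive for $s<t$ and negative for $s>t$. For large $r$ these signs hold for all $s\neq t$ at once. Indeed, $u_1>0$ eventually, so $\ell_s/\rho_2^s$ decreases in $s$, and only the dates adjacent to $t$ need checking.

Put $\sigma_s=\ind\{s<t\}$ for $s\neq t$, and define the convex Lipschitz function
\[
F(\ell)=\sup\big\{\E[\beta_0^t\ell y_t+\widetilde U]:\text{ plans with }y_s=\sigma_s\text{ for all }s\ne t\big\}.
\]
For large $r$, the objective at $u^+$ equals a constant plus
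\[
\E[\beta_0^t\ell y_t+\widetilde U]-\sum_{s\ne t}\beta_0^s|\ell_s|\,P(y_s\ne\sigma_s).
\]
The optimal plan therefore has $\E[\beta_0^t\ell y_t+\widetilde U]\ge F(\ell)$. Replace its $y_s$ by $\sigma_s$ for all $s\neq t$. This changes $\E\widetilde U$ by at most
$\sum_{s\ne t}\beta_0^s\{\E\widetilde C_s^2\,P(y_s\ne\sigma_s)\}^{1/2}$,
which tends to zero by Lemma~\ref{lem:large} and dominated convergence. The modified plan is admissible in the definition of $F$, so for every $\tilde\ell$,
\[
F(\tilde\ell)\ge F(\ell)+\beta_0^t\,p_t(u^+)(\tilde\ell-\ell)-o(1).
\]
Every limit point of $\beta_0^tp_t(u^+)$ is thus a subgradient of $F$ at $\ell$. It follows that $p_t(u^+)\to\beta_0^{-t}F'(\ell)$ for almost every $\ell$. The same argument applies at $u^-$, with $\sigma_s=\ind\{s>t\}$.

\textbf{Step 3: integration.} Define $\tilde v$ as $v$ with $\widetilde U$ in place of $U$. At $u^+$, the choices $y_t=0$ and $y_t=1$ give the paths $\sigma^t$ and $\sigma^{t+1}$. By \eqref{eq:lip}, the quantities
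\[
F(\ell)-\tilde v(\sigma^t)\quad(\ell<0)\qquad\text{and}\qquad F(\ell)-\beta_0^t\ell-\tilde v(\sigma^{t+1})\quad(\ell>0)
\]
lie between $0$ and $\beta_0^t\E(\widetilde C_t-|\ell|)_+$. They vanish as $|\ell|\to\infty$. By \eqref{eq:dom} and dominated convergence,
\[
\int_{-r_t}^{r_t}\{p_t(u^+)-\ind\{\ell>0\}\}\,d\ell\to\beta_0^{-t}\{\tilde v(\sigma^{t+1})-\tilde v(\sigma^t)\}.
\]
The corresponding limit at $u^-$ is $\beta_0^{-t}\{\tilde v(1-\sigma^t)-\tilde v(1-\sigma^{t+1})\}$. Hence \eqref{eq:loop} converges to
\[
\beta_0^{-t}\{\tilde v(\sigma^t)+\tilde v(1-\sigma^t)-\tilde v(\sigma^{t+1})-\tilde v(1-\sigma^{t+1})\}.
\]
The difference $\tilde v-v$ is linear in the path, so it cancels. The limit is $c_t$.
\end{proof}

\begin{lemma}[Sufficiency of the instruments]\label{lem:fourier}
Let $q$ be positive and $C^1$, with $q$ and $\nabla q$ integrable. A bounded field $m$ is curl--free if and only if $\int\nabla(e^{\im\omega'z}q)\wedge m\,dz=0$ for almost every $\omega$.
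\end{lemma}

\begin{proof}
If $m$ is curl--free, use the test function $\chi(|z|/R)e^{\im\omega'z}q(z)$ and let $R\to\infty$. Conversely, integrate the identity against the Fourier transform of a smooth compactly supported $\varphi$. This gives $\int\nabla(\varphi q)\wedge m\,dz=0$. By mollification the same holds for all compactly supported $C^1$ functions $\varphi$. Every test function has the form $\varphi q$.
\end{proof}

\begin{lemma}[Regular zeros]\label{lem:zero}
Let $M_*$ be a $C^1$ map from the compact convex set $\Theta$ to a Hilbert space. Suppose that its only zero is an interior point $\vt_*$, where its derivative $G$ is injective.
\begin{enumerate}
\item[(i)] There are $\epsilon,\kappa>0$ such that every map $M$ within $\epsilon$ of $M_*$ in $C^1(\Theta)$ that has a zero $\vt_0$ satisfies \eqref{eq:kappa}.
\item[(ii)] Let $\widehat M\to M_*$ in $C^1(\Theta)$ in probability, with $\|\widehat M(\vt_*)\|=O_p(n^{-1/2})$. Then a minimizer of $\|\widehat M\|$ satisfies
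$\widehat\vt-\vt_*=-(G^*G)^{-1}G^*\widehat M(\vt_*)+o_p(n^{-1/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\lambda>0$ be the least singular value of $G$. Choose an open ball around $\vt_*$ on which $\partial M_*$ is within $\lambda/4$ of $G$. Choose $\epsilon\le\lambda/4$ such that $\|M_*\|\ge2\epsilon$ outside the ball. There $\|M\|\ge\epsilon$, so $\vt_0$ lies inside. In the ball, integration along segments gives $\|M(\vt)\|\ge\lambda|\vt-\vt_0|/2$. Take $\kappa=\min(\lambda/2,\epsilon/\mathrm{diam}\,\Theta)$.

(ii) Uniform convergence and uniqueness of the zero give consistency. With probability tending to one, the first--order condition holds at $\widehat\vt$. It can be written as
\[
\{G+o_p(1)\}^*\big[\widehat M(\vt_*)+\{G+o_p(1)\}(\widehat\vt-\vt_*)\big]=0 .
\]
Solving for $\widehat\vt-\vt_*$ gives the claim.
\end{proof}

\section{Proofs of Main Results}\label{app:main}

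\subsection{Proof of Proposition~\ref{prop:sym}}

Let $W(z)$ be the maximum of \eqref{eq:red}. It is a supremum of affine functions with bounded slopes, so it is convex and Lipschitz. The plan chosen at $z$ is available at any $\tilde z$, which gives
\[
W(\tilde z)\ge W(z)+m_{\vt_0}(z)'(\tilde z-z).
\]
Hence $m_{\vt_0}=\nabla W$ almost everywhere. The gradient of a Lipschitz function is curl--free. \qed

\subsection{Proof of Theorem~\ref{thm:id}}

\textbf{Part (i).} Let $\phi$ be the characteristic function of $\eta_t$. The pair $(\eta_0-\eta_2,\eta_1-\eta_2)$ is observed, and its characteristic function is $\phi(a)\phi(b)\phi(-a-b)$. Because $\E\eta_t=0$, the logarithmic gradient of this function in $b$ at $b=0$ is $-\nabla\phi(-a)/\phi(-a)$. This determines $\phi$ and $f$, as in Kotlarski (1967).

For $t<T$, the innovation $\eta_T$ is independent of $(\eta_0,y_t)$. Therefore
\[
\E[y_te^{\im\omega'\zeta}]=\phi(-\omega)\int e^{\im\omega'z}p_t(z)f(z)\,dz,
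\]
which determines $p_t$ almost everywhere. By Lemma~\ref{lem:large}, $p_0(Rz)\to\ind\{\theta_0'z>0\}$ locally in $L^1$. With the normalization, this determines $\theta_0$. The quantities $\mathcal L_R(p_t\nu_t)$ are then identified for $t=0,1$, and so are $c_0$ and $c_1$ by Lemma~\ref{lem:circ}. Equation~\eqref{eq:closed} completes the proof of this part.

\textbf{Part (ii).} Suppose that $m_\vt$ is curl--free. Lemma~\ref{lem:sep} at $t=0$ gives $\theta_0\wedge\theta=0$, so $\theta=\theta_0$. Thus $\sum_t\beta^t\mathcal L_R(p_t\nu_t)=0$ for every $R$. Let $R\to\infty$ and put $\lambda=\beta/\beta_0$. By Lemma~\ref{lem:circ} and dominated convergence,
\begin{equation}\label{eq:factor}
0=\sum_{t\ge0}\beta^tc_t=\sum_{t\ge0}\lambda^t(\Gamma_{t+1}-\Gamma_t)=(1-\lambda)\sum_{t\ge1}\lambda^{t-1}\Gamma_t .
\end{equation}
The series converge absolutely, because \eqref{eq:lip} gives $|\Gamma_t|\le2\sum_{s\ge t}\beta_0^s\E C_s=O(\beta_0^t)$. The last sum is nonzero by Assumption~\ref{a:g}. Hence $\beta=\beta_0$.

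Now take a direction $(\dot\theta,\dot\beta)$, where the first coordinate of $\dot\theta$ is zero. Suppose that the derivative
\[
\sum_tp_t\{\beta_0^t(A^t)'\dot\theta+\dot\beta\,t\beta_0^{t-1}\nu_t\}
\]
is curl--free. Lemma~\ref{lem:sep} gives $\theta_0\wedge\dot\theta=0$, so $\dot\theta=0$. Lemma~\ref{lem:circ} then gives $\dot\beta\sum_tt\beta_0^{t-1}c_t=0$. The last two equalities in \eqref{eq:factor} hold for all $\beta\in(0,1)$. Differentiating them at $\beta_0$ yields
\[
\sum_tt\beta_0^{t-1}c_t=-\beta_0^{-1}\sum_{t\ge1}\Gamma_t\ne0 .
\]
Thus $\dot\beta=0$. \qed

\subsection{Proof of Theorem~\ref{thm:clt}}

\textbf{Step 1: the population moments.} Integrating out the normal vector $\eta_T$ gives
\[
\E[g(\zeta)(\omega)\mid\eta_0=z]=e^{-\omega'\Sigma\omega/2}e^{\im\omega'z}(\Sigma^{-1}z-\im\omega)
=-e^{-\omega'\Sigma\omega/2}\,\frac{\nabla\{e^{\im\omega'z}f(z)\}}{f(z)} .
\]
Since $\eta_T$ is independent of $(\eta_0,y_t)$ for $t<T$,
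\begin{equation}\label{eq:M}
M(\vt)(\omega)=-e^{-\omega'\Sigma\omega/2}\int\nabla(e^{\im\omega'z}f)\wedge m_\vt\,dz .
\end{equation}
The same identity holds for derivatives in $\vt$. By Proposition~\ref{prop:sym}, Theorem~\ref{thm:id}(ii) and Lemma~\ref{lem:fourier}, $M$ vanishes exactly at $\vt_0$, and $G$ is injective. Lemma~\ref{lem:zero}(i) then gives \eqref{eq:kappa} for some $\kappa>0$.

\textbf{Step 2: sampling and truncation.} Write $\widehat M=M+Z_n-Q_T$, where $Z_n=\widehat M-\E\widehat M$ and $Q_T$ collects the terms of $M$ with $t\ge T$. Since $\|g(\zeta)\|\le C(1+|\zeta|)$ and $\zeta\sim\mathcal N(0,2\Sigma)$, we have $\|N_t\|\le C$ and $\E\|\widehat N_t-N_t\|^2\le C/n$. Also $|A^t|\le C\rho^t$. Summing over $t$ gives
\begin{equation}\label{eq:bounds}
\E\|Z_n\|_{C^1(\Theta)}\le\frac C{\sqrt n},\qquad\|Q_T(\vt_0)\|\le C(\beta_0\rho)^T,\qquad\|Q_T\|_{C^1(\Theta)}\le CT(\beta_U\rho)^T .
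\end{equation}
The constant depends only on $A$, $\Sigma$ and $\Theta$. The rate condition forces $T\to\infty$, so Lemma~\ref{lem:zero}(ii) yields the expansion in \eqref{eq:lin}.

\textbf{Step 3: the limit.} Let $\eta^*$ be a copy of $\eta_0$ that is independent of everything else, and put $\zeta^*=\eta_0-\eta^*$. The pair $(\zeta,Y)$ has the same law as $(\zeta^*,Y)$, and $Y$ converges uniformly to $Y_\infty=\sum_t\beta_0^ty_t\nu_t$. The summands in \eqref{eq:lin} therefore have means $o(n^{-1/2})$, bounded fourth moments, and variances tending to
\[
\Omega=\mathrm{Var}\big(\Lambda\{g(\zeta^*)\wedge Y_\infty\}\big).
\]
Lyapunov's theorem gives the normal limit. Replacing $\vt_0$ and $G$ by $\widehat\vt$ and $\partial\widehat M(\widehat\vt)$ changes summand $i$ by at most $o_p(1)(1+|\zeta_i|)$, with one $o_p(1)$ factor for all $i$. Hence the sample variance is consistent.

Suppose that $a'\Omega a=0$. There is a continuous vector function $H$ such that $a'\Lambda\{g(\zeta)\wedge b\}=H(\zeta)'b$ for all $b\in\R^k$. The variable $H(\zeta^*)'Y_\infty$ has mean zero and variance zero. Since $\eta^*$ has full support, for every $\zeta\in\R^k$ we have $H(\zeta)'Y_\infty=0$ almost surely. Conditioning on $\eta_0$ and applying Lemma~\ref{lem:sep} gives $H(\zeta)'\nu_t=0$ for all $t$. If the $\nu_t$ span $\R^k$, then $H=0$. Thus $a'\Lambda M(\vt)=0$ for all $\vt$, and differentiation gives $a'=a'\Lambda G=0$.

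\textbf{Step 4: an estimated first step.} Choose an operator norm in which $A$ has norm below one. Near $A$, the first two derivatives of $A^t$ are $O(t^2)$, which is summable against $\beta_U^t$. Put $X=1+|x_{-1}|+|x_0|+|x_{T-1}|+|x_T|$. Its fourth moment is bounded in $T$. Uniformly over $\Theta$ and a neighborhood of $\tau$, the first derivatives of a summand of $\widehat M$ in $(\vt,\tau)$ have norm at most $CX^2$. The second derivatives have norm at most $CX^3$.

Therefore $\widehat M(\cdot\,;\widehat\tau)\to M$ in $C^1(\Theta)$ in probability. Taylor's theorem and Chebyshev's inequality also give
\[
\widehat M(\vt_0;\widehat\tau)=\widehat M(\vt_0;\tau)+D_T(\widehat\tau-\tau)+O_p(n^{-1}).
\]
Lemma~\ref{lem:zero}(ii) now proves part (ii). \qed

\subsection{Proof of Proposition~\ref{prop:kernel}}

Let $g^\circ(z)(\omega)=-e^{\im\omega'z}\{\im\omega f(z)+2\nabla f(z)\}$. With this instrument, the population moment is
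\[
M^\circ(\vt)(\omega)=-\int\nabla(e^{\im\omega'z}f^2)\wedge m_\vt\,dz .
\]
As in Step 1 above, now with $q=f^2$, its only zero is $\vt_0$ and its derivative there is injective.

Each $\widehat N_t$ is a second--order $U$--statistic with values in a Hilbert space. Let $i$ index the choice and $j$ the observation used in $\widehat f_i$. Uniformly in $t$, the bias is $O(h^s)$ and the kernel has second moment $O(h^{-k-2})$. The degenerate part of the Hoeffding decomposition therefore has mean square $O(n^{-2}h^{-k-2})=o(n^{-1})$. The projection on $i$ is bounded, and the projection on $j$ is $O(h^{-1})$. Since $nh^2\to\infty$, summing over $t$ shows that $\widehat M\to M^\circ$ in $C^1(\Theta)$ in probability.

At $\vt_0$, the mean of $\widehat M$ is $O(h^s+(\beta_0\rho)^T)=o(n^{-1/2})$. The projection on $i$ converges in mean square to $g^\circ(\eta_{i0})\wedge Y_{i\infty}$. With $K_h=h^{-k}K(\cdot/h)$, the projection on $j$ equals
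\[
-\int e^{\im\omega'z}f(z)\,(\im\omega K_h+2\nabla K_h)(z-\eta_{j0})\wedge m_{\vt_0}(z)\,dz+O\big((\beta_0\rho)^T/h\big),
\]
and the remainder tends to zero. Apply Proposition~\ref{prop:sym} to the test function $K_h(z-\eta_{j0})e^{\im\omega'z}f(z)$. This removes $\nabla K_h$ and turns the leading term into
\[
-\int K_h(z-\eta_{j0})\,g^\circ(z)\wedge m_{\vt_0}(z)\,dz .
\]
This expression is bounded, and it converges almost surely by Lebesgue's differentiation theorem. Hence
\[
\sqrt n\,\widehat M(\vt_0)=\frac1{\sqrt n}\sum_ig^\circ(\eta_{i0})\wedge\{Y_{i\infty}-m_{\vt_0}(\eta_{i0})\}+o_p(1).
\]
The summands are i.i.d., centered and bounded. Lemma~\ref{lem:zero}(ii) and the central limit theorem finish the proof. \qed

\subsection{Proof of Theorem~\ref{thm:minimax}}

\textbf{Step 1: the upper bound.} By \eqref{eq:kappa} and $\|\widehat M(\widehat\vt)\|\le\|\widehat M(\vt_0)\|$,
\[
\kappa|\widehat\vt-\vt_0|\le2\sup_\Theta\|Z_n\|+2\|Q_T(\vt_0)\|+\|Q_T\|_{C^1(\Theta)}\,|\widehat\vt-\vt_0| .
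\]
By \eqref{eq:bounds}, the last coefficient is below $\kappa/2$ for all large $T$, uniformly over the class. For those $T$, taking expectations gives the bound. The remaining values of $T$ are finite in number and are covered by the boundedness of $\Theta$.

\textbf{Step 2: a family of switching cost models.} Set $\mu$, $x_{-1}$ and $y_{-1}$ to zero. Each agent has a type $j$, uniform on $\{1,2,3\}$, and an integer duration $D$ with $P(D\ge t\mid j)=s_{jt}$, where $1=s_{j0}\ge s_{j1}\ge\dots\ge0$. She also has an independent standard normal shock $\upsilon$. Her information is $\mathcal G_t=\sigma(j,\upsilon,\min(D,t))$. For a parameter $\vt$, put
\[
w_j=\sum_t\beta^ts_{jt}(A^t)'\theta,\qquad b_j=w_j/|w_j| .
\]
For $L\ge2/(1-\beta)$, consider Example~\ref{ex:switch} with true parameter $\vt$, $\alpha=0$, $\gamma=L^2$ and
\[
\varepsilon_0=|w_j|\upsilon-L\sum_{t\ge1}\beta^ts_{jt},\qquad\varepsilon_t=-L^2+L\,(2\cdot\ind\{D\ge t\}-1)\quad(t\ge1).
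\]
This is a discounted Markov decision problem with two actions and rewards of linear growth, so it has a measurable optimal plan. After date $0$, entry costs $L^2$. Apart from the index, being active pays $L$ while $t\le D$ and $-L$ afterwards.

For any plan, define the committed plan $\bar y_t=y_0\ind\{D\ge t\}$. On every path,
\[
U(\bar y)-U(y)\ge L\sum_t\beta^t|y_t-\bar y_t| .
\]
If $y_0=1$, this holds because $\bar y$ pays no entry cost and each deviation loses $L$. If $y_0=0$ and the first entry is at $t$, it holds because the loss is at least $\beta^t\{L^2-L/(1-\beta)\}\ge\beta^tL/(1-\beta)$.

Fix $\eta_0=z$, let $y$ be optimal, and let $J$ denote the objective. Then
\[
J(y)-J(\bar y)+\frac L2\sum_t\beta^tP(y_t\ne\bar y_t)\le\sum_t\beta^t\,\E\big(|x_t'\theta|-L/2\big)_+ .
\]
The right side tends to zero as $L\to\infty$. Since $J(y)\ge J(\bar y)$, both $J(y)-J(\bar y)$ and $P(y_t\ne\bar y_t)$ tend to zero. A direct calculation gives $J(\bar y)=\E[y_0|w_j|(b_j'z+\upsilon)]$. Comparison with the best committed plan gives $J(y)\ge\E[|w_j|(b_j'z+\upsilon)_+]$. Thus $y_0$ converges in probability to $\ind\{b_j'z+\upsilon>0\}$. Integrating over $z$, for each $t$,
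\begin{equation}\label{eq:limit}
P\big(y_t\ne\ind\{b_j'\eta_0+\upsilon>0\}\,\ind\{D\ge t\}\big)\to0\quad\text{as }L\to\infty .
\end{equation}
The resulting distribution of the data is called the limit law. For given $n$ and $T$, a large $L$ brings the law of the sample arbitrarily close to it in total variation.

\textbf{Step 3: these models belong to the class.} Let $\rho_1<\dots<\rho_k=\rho$ be the eigenvalues of $A$, with eigenvectors $e_1,\dots,e_k$. Choose an interior point $\vt_*=(\theta_*,\bar\beta)$ with $\theta_*'e_l\ne0$ for all $l$. Consider the limit law at $\vt_*$ with $s_{jt}=j/4$ for all $t\ge1$, and let $M_*$ be the map \eqref{eq:M} for this law. With $\Phi$ the standard normal distribution function and $\Psi(\vt)=\sum_{t\ge1}\beta^t(A^t)'\theta$,
\[
m_\vt(z)=\frac13\sum_j\Phi(b_j'z)\,w_j(\vt),\qquad w_j(\vt)=\theta+\frac j4\,\Psi(\vt),
\]
where $b_j$ is the direction of $w_j(\vt_*)$.

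The ratios $\Psi(\vt_*)'e_l/\theta_*'e_l=\bar\beta\rho_l/(1-\bar\beta\rho_l)$ are distinct. Hence $\theta_*$ and $\Psi(\vt_*)$ are linearly independent, and no two $b_j$ are parallel. The field is curl--free exactly when $\sum_j\Phi'(b_j'z)\,b_j\wedge w_j(\vt)=0$ for all $z$. Let $z$ tend to infinity in a direction orthogonal to just one $b_j$. This shows that the condition is equivalent to $w_j(\vt)=\lambda_jw_j(\vt_*)$ for some scalars $\lambda_j$.

Because $w_1+w_3=2w_2$ at every parameter, the $\lambda_j$ equal a common value $\lambda$. Then $\theta=\lambda\theta_*$ and $\Psi(\vt)=\lambda\Psi(\vt_*)$. The normalization gives $\lambda=1$, and strict monotonicity of $\beta\rho_1/(1-\beta\rho_1)$ gives $\beta=\bar\beta$. For a directional derivative, the same argument gives $\dot\theta=\lambda\theta_*$ and $\dot\Psi=\lambda\Psi(\vt_*)$. Now the normalization gives $\lambda=0$, so $\dot\theta=0$ and $\dot\beta=0$. By Lemma~\ref{lem:fourier}, $M_*$ satisfies the hypotheses of Lemma~\ref{lem:zero}.

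Take any model from Step 2 with parameter near $\vt_*$ and with $s_{jt}=j/4$ for $1\le t<T$. It satisfies Assumptions~\ref{a:x}--\ref{a:theta}. By dominated convergence and \eqref{eq:limit}, its map $M$ is close to $M_*$ in $C^1(\Theta)$ when $T$ is large and $L$ is then chosen large. By Proposition~\ref{prop:sym}, $M$ vanishes at the true parameter. If $\beta\le\bar\beta$, Lemma~\ref{lem:zero}(i) places the model in $\mathcal P(\bar\beta,\kappa)$ for a fixed $\kappa>0$.

\textbf{Step 4: the term $(\bar\beta\rho)^T$.} Define baseline sequences by
\[
s_{jt}=\frac j4\quad(1\le t<T),\qquad s_{j,T-1+l}=\frac j4\Big(1-\frac l{k+1}\Big)_+\quad(l\ge1),
\]
and let $V_j(r)=\sum_ts_{jt}r^t$. Then $w_j'e_l=(\theta'e_l)V_j(\beta\rho_l)$.

For small $\delta>0$, define $\vt_\delta$ in one of two ways. In the first, keep $\beta=\bar\beta$, multiply $\theta_*'e_k$ by $1+\delta$, leave the other $\theta_*'e_l$ unchanged, and renormalize. In the second, which is used when $k=2$, keep $\theta=\theta_*$ and set $\beta=\bar\beta-\delta$. In both cases $|\vt_\delta-\vt_*|$ is of exact order $\delta$. Moreover, the ratios
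\[
r_{jl}=\frac{(\theta_\delta'e_l)\,V_j(\beta_\delta\rho_l)}{(\theta_*'e_l)\,V_j(\bar\beta\rho_l)}
\]
equal $1+O(\delta)$ uniformly in $T$, and $r_{j1}=\dots=r_{j,k-1}$.

The first model has parameter $\vt_\delta$ and the baseline sequences. The second has parameter $\vt_*$ and the sequences with generating functions
\[
V_j(r)+a_jr^T\Pi(r),\qquad\Pi(r)=\prod_{l<k}(r-\bar\beta\rho_l),\qquad
a_j=\Big(\frac{r_{jk}}{r_{j1}}-1\Big)\frac{V_j(\bar\beta\rho)}{(\bar\beta\rho)^T\,\Pi(\bar\beta\rho)} .
\]
Only the terms $s_{jT},\dots,s_{j,T+k-1}$ change, and each changes by $O(\delta(\bar\beta\rho)^{-T})$. The baseline falls by at least $1/\{4(k+1)\}$ at each step from $T-1$ to $T+k$. Taking $\delta=c(\bar\beta\rho)^T$ with a small constant $c$ therefore keeps the new sequences nonincreasing and nonnegative.

By construction, $w_j$ in the first model is $r_{j1}>0$ times $w_j$ in the second. The two models thus have the same $b_j$, and the same $s_{jt}$ for $t<T$. By \eqref{eq:limit}, their limit laws for the observed data are identical.

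\textbf{Step 5: the term $n^{-1/2}$.} Now give both $\vt_*$ and $\vt_\delta$ the baseline sequences. Their vectors $b_j$ differ by $O(\delta)$. Under the limit laws, the data are the same function of $j$, $D$, the innovations and $b_j'\eta_0+\upsilon$. Given the other variables, the last is normal with unit variance. The Kullback--Leibler divergence per individual is therefore $O(\delta^2)$. For $\delta=cn^{-1/2}$ with small $c$, Pinsker's inequality puts the two samples within $1/4$ of each other in total variation.

\textbf{Step 6: conclusion.} Let $n$ and $T$ exceed fixed constants. In either Step 4 or Step 5, choose $L$ so large that both models belong to $\mathcal P(\bar\beta,\kappa)$ and the sample laws are within $1/2$ in total variation. For any estimator, the triangle inequality shows that the two risks sum to at least $|\vt_\delta-\vt_*|/2$. Taking the larger of the two choices of $\delta$ proves the lower bound. It applies to $\theta$ under the first definition of $\vt_\delta$, and to $\beta$ under the second.

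Finally, the class does not depend on $n$ or $T$, so the minimax risk is nonincreasing in both. Reducing $c$ extends the bound to all $n,T\ge1$. \qed

\end{document}
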